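\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}

\title{Spectral gap of $\beta$ matrix models with non-convex potentials:\\
Arrhenius and Eyring--Kramers laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectral gap of Dyson Brownian motion, i.e., the best constant in the Poincar\'e
inequality, for $\beta$ matrix models with non-convex polynomial potentials. For all $\beta>0$ and all
potentials with a regular equilibrium measure we find the exact exponential order of the gap.
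In the absence of traps we prove that the gap has a positive limit. For two interval supports we find the gap
up to a factor $1+o(1)$, under a condition which holds for every quartic potential with such a support.
For the double well $\lambda^4/4-c\lambda^2/2$ this gives the asymptotics of the gap for all $c\ne2$.
\end{abstract}

\section{Introduction and main results}\label{s:1}

The subject of this paper is the speed at which the eigenvalues of a random matrix relax to the distribution
\begin{equation}\label{p}
p_n(\lambda)=Q_n^{-1}\prod_{i=1}^ne^{-bnV(\lambda_i)}\prod_{i<j}(\lambda_j-\lambda_i)^\beta,
\qquad\lambda_1<\dots<\lambda_n,\quad b=\beta/2>0.
\end{equation}
We write $\PP$ and $\E$ for the corresponding probability and expectation, and
$\mu_n=n^{-1}\sum\delta_{\lambda_i}$. The spectral gap is
\begin{equation}\label{gap}
\gamma_n=\inf\{\D(f):\ \E f=0,\ \E f^2=1\},\qquad \D(f)=\frac1{bn}\E|\nabla f|^2,
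\end{equation}
where $f$ is bounded and Lipschitz. The form $\D$ corresponds to the generator of Dyson Brownian motion,
\begin{equation}\label{gen}
\mathcal L=\frac1{bn}\sum_i\partial_i^2+\sum_iF_i\partial_i,\qquad
F_i=\frac2n\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-V'(\lambda_i).
\end{equation}
For $\beta=1,2,4$ this is the motion of the eigenvalues under the Langevin dynamics of the matrix.

If $V$ is uniformly convex, then so is $-\log p_n$, and $\gamma_n\ge\inf V''$ (see \cite{BL,CL}).
Much less is known without convexity. Biane and Speicher \cite{BS} showed that for deep wells the $n=\infty$
dynamics need not converge to equilibrium, although the dynamics converges for each finite $n$. For
$V=\lambda^4/4-c\lambda^2/2$ with $0<c\le2$, convergence of the $n=\infty$ dynamics was conjectured in \cite{LLX} and
proved in \cite{DGM}. These results do not determine the behavior of $\gamma_n$. In \cite{BEY} a one interval
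model was made convex by adding a penalty to the Hamiltonian, which gives functional inequalities for the
penalized measure. In the physics literature the exponentially small effects in matrix models are attributed to
the tunnelling of single eigenvalues \cite{Da,BDE}.

For diffusions with small noise in a fixed dimension the picture is complete. The exponential order of the
gap was found in \cite{HKS}, and the Eyring--Kramers prefactor in \cite{BGK,HKN}. See also \cite{MS},
and \cite{BD} for a lattice model of growing dimension. These methods rest on the Laplace approximation near
critical points. It fails for (\ref{p}), where the spacings fluctuate on their own scale.
The recent bounds of \cite{BM} concern Coulomb gases of higher dimension in the mean field scaling.
To our knowledge, even the exponential order of $\gamma_n$ has not been found for a general non-convex $V$.

Our starting point is the treatment of multi interval supports by Shcherbina \cite{S1}. There the partition
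function is written as a sum over the numbers $\bar k=(k_1,\dots,k_q)$ of eigenvalues in the intervals. The
interaction between the intervals is replaced by effective potentials, so that each term becomes a product of
one interval partition functions, whose logarithms are known up to $O(1)$. In \cite{S1} this serves to bound a
determinant. The error was later reduced to $o(1)$ for all $\beta$ in \cite{S2,BG}.

We show that the same decomposition describes the slow dynamics. Each term relaxes in a time of order one, and
a tunnelling eigenvalue acts as one more interval, with its own effective potential. The precision of the
factorization is essential here, since an error of order $n$ would be as large as the barriers themselves.
The gap also feels the configurations of probability $e^{-cn^2}$, and these need separate arguments.

To state the results, we call a probability measure $\mu$ \emph{stationary} if
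\begin{equation}\label{stat}
A_v(\mu):=\iint\frac{v(x)-v(y)}{x-y}\,d\mu(x)d\mu(y)-\int V'v\,d\mu=0,\qquad v\in C_c^\infty(\mathbb R).
\end{equation}
These are the critical measures of \cite{MFR}. Approximating $v=x$ and $v=(z-x)^{-1}$, we get $\int xV'd\mu=1$
and, for $g_\mu(z)=\int(z-x)^{-1}d\mu(x)$,
\begin{equation}\label{R}
(V'(z)-2g_\mu(z))^2=R_\mu(z):=V'(z)^2-4\int\frac{V'(z)-V'(x)}{z-x}\,d\mu(x).
\end{equation}
Thus, for a confining polynomial $V$, the measure $\mu$ lives on finitely many compact intervals and has the density
$(2\pi)^{-1}(-R_\mu)_+^{1/2}$. Its effective potential
\[U_\mu(x)=V(x)-2\int\log|x-y|\,d\mu(y)\]
is of class $C^1$, and $(U_\mu')^2=(R_\mu)_+$. The equilibrium measure $\mu_V$ is the only stationary measure
for which $U_\mu=\min U_\mu$ on the whole support. We denote its density by $\rho$ and its support by $\sigma$,
and put $U=U_{\mu_V}$, $U^*=\min U$.

\medskip\noindent\textbf{Condition C1.} \textit{$V$ is a real polynomial of even degree $2m\ge4$ which tends to
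$+\infty$ at infinity.}

\medskip\noindent\textbf{Condition C2.} \textit{The measure $\mu_V$ is regular: $\rho$ is positive inside each
component $\sigma_\alpha=[E_{2\alpha-1},E_{2\alpha}]$, $\alpha=1,\dots,q$, of $\sigma$, it vanishes exactly as a
square root at the endpoints, and $U>U^*$ outside $\sigma$.}

\medskip\noindent Condition C2 holds generically \cite{KM}. The barrier on the way from $x$ to $y$ is
\[B_\mu(x,y)=\max\{U_\mu(t):\ t\text{ between }x\text{ and }y\}-U_\mu(x).\]
We define the depth of a stationary measure by
\begin{align*}
D(\mu)&=\inf\{B_\mu(x,y):\ x\in\supp\mu,\ U_\mu(y)<U_\mu(x)\},\qquad\mu\ne\mu_V,\\
D(\mu_V)&=\sup\{B_{\mu_V}(x,y):\ x\in\mathbb R,\ y\in\sigma\},
\end{align*}
and let $D_V$ be the supremum of $D(\mu)$ over all stationary $\mu$. It is finite, since the polynomials
$R_\mu$ form a bounded family.

\begin{theorem}\label{t:1}
Under conditions C1--C2, for any $\beta>0$,
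\[\lim_{n\to\infty}\frac1n\log\gamma_n=-\frac\beta2\,D_V.\]
\end{theorem}

In particular, the gap is exponentially small if $q\ge2$. It is also exponentially small if $q=1$ and $U$ has
a local maximum outside $\sigma$. The next theorem treats the case without traps. For $v\in L_2(\mu_V)$ set
\begin{equation}\label{Hess}
\mathcal H(v)=\iint\Big(\frac{v(x)-v(y)}{x-y}\Big)^2d\mu_V(x)d\mu_V(y)+\int V''v^2d\mu_V,\qquad
\gamma_*=\inf_{\|v\|=1}\mathcal H(v).
\end{equation}

\begin{theorem}\label{t:2}
Let C1--C2 hold. Assume that $\mu_V$ is the only stationary measure and that $U'\ne0$ outside $\sigma$.
Then $\gamma_n\to\gamma_*>0$ for any $\beta>0$.
\end{theorem}

For two intervals we can find the prefactor, provided that the barrier between them is the main obstacle.

\medskip\noindent\textbf{Condition C3.} \textit{We have $q=2$, the maximum of $U$ on $[E_2,E_3]$ is attained at
a single point $\zeta$, and $U''(\zeta)<0$. With $\Delta=U(\zeta)-U^*$, we have $B_{\mu_V}(x,y)<\Delta$ for
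$x\notin\sigma$, $y\in\sigma$, and $D(\mu)<\Delta$ for each stationary $\mu\ne\mu_V$.}

\medskip\noindent Write $L\nu(x)=\int\log|x-y|\,d\nu(y)$ and $L[\nu,\nu']=\int L\nu\,d\nu'$. Let $\omega_x$
and $G(\cdot,x)$ be the harmonic measure and the Green function of $\overline{\mathbb C}\setminus\sigma$ with
pole $x$, and set
\[a_x=\omega_x(\sigma_1),\qquad\log r_x=\lim_{z\to x}\big(G(z,x)+\log|z-x|\big),\qquad
\log\hat\rho_x=\int\log\rho\,d\omega_x.\]
Let $\psi$ be the signed measure with masses $1$ on $\sigma_1$ and $-1$ on $\sigma_2$ such that $L\psi$ is
constant on each interval. Put
\[\tau=-L[\psi,\psi]>0,\qquad s_n=n\mu_V(\sigma_1)+\frac{b-1}{2b\tau}\int\log\rho\,d\psi.\]
Finally, let $\Lambda(s)$ be the spectral gap of the following birth and death chain on $\mathbb Z$:
\begin{equation}\label{Lam}
\Lambda(s)=\inf\Big\{\sum_je^{-b\tau(j+a_\zeta-s)^2}(\Phi_{j+1}-\Phi_j)^2:\
\sum_je^{-b\tau(j-s)^2}\Phi_j=0,\ \sum_je^{-b\tau(j-s)^2}\Phi_j^2=1\Big\}.
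\end{equation}

\begin{theorem}\label{t:3}
Under conditions C1--C3 the function $\Lambda$ is positive, continuous and $1$-periodic, and for any $\beta>0$
\begin{equation}\label{EK}
\gamma_n=\big(\Lambda(s_n)+o(1)\big)\,t_n,\qquad
t_n=\Big(\frac{|U''(\zeta)|}{2\pi bn}\Big)^{1/2}\frac{\Gamma(b)}{2\pi r_\zeta}\,
(2\pi bn\,r_\zeta\hat\rho_\zeta)^{1-b}\,e^{-bn\Delta}.
\end{equation}
\end{theorem}

For quartic potentials the assumptions can be checked by hand. An affine change of variable and the addition of
a constant bring any of them to the form below.

\begin{theorem}\label{t:4}
Let $V(x)=x^4/4-cx^2/2-hx$ and $P(x)=V'(x)^2-4x^2$.

\noindent(i) If $P''$ has a non-real zero, then Theorem \ref{t:2} applies. This is the case for $h=0$, $c<2$.

\noindent(ii) If $\sigma$ consists of two intervals, then Theorem \ref{t:3} applies.

\noindent(iii) Let $h=0$ and $c=w+w^{-1}$ with $w>1$. Then
\[\gamma_n=\big(\Lambda(n/2)+o(1)\big)\frac{\Gamma(b)}{(2\pi)^{3/2}}\,(c^2-4)^{\frac54-\frac{3b}2}\,
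w^{\frac32(b-1)}\,(bn)^{\frac12-b}\,e^{-bn\Delta},\qquad\Delta=\frac c4\sqrt{c^2-4}-\log w.\]
In (\ref{Lam}) we have $a_\zeta=1/2$ and $\tau=2\pi K(k)/K(\sqrt{1-k^2})$, where $k^2=(c-2)/(c+2)$ and $K$ is the
complete elliptic integral.
\end{theorem}

\begin{remark}
Potentials which violate C2, such as the double well with $c=2$, are not covered. If $D_V=0$ but the assumptions
of Theorem \ref{t:2} fail, we obtain only $\gamma_n=e^{o(n)}$.
\end{remark}

Section \ref{s:2} contains the proof of Theorem \ref{t:1}, and Section \ref{s:3} the proofs of
Theorems \ref{t:2}--\ref{t:4}. Both use four lemmas whose proofs are postponed to Section \ref{s:4}.
Except in Theorem \ref{t:4} and its proof, $c$ and $C$ denote positive constants independent of $n$.

\section{Proof of Theorem \ref{t:1}}\label{s:2}

Convergence and neighborhoods of measures refer to the Wasserstein distance $\W$ of order $2m-2$. It equals the
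$L_{2m-2}(0,1)$ distance between quantile functions. Hence $\W(\mu_n,\mu)$ is a convex $1$-Lipschitz function of
the ordered vector $\lambda$.

For an ordered configuration $y$ with any number of points, let $\mu_y$ be its empirical measure, and set
\[w(y)=\prod_ie^{-bnV(y_i)}\prod_{i<j}|y_i-y_j|^\beta,\qquad U_y(x)=V(x)-\frac2n\sum_i\log|x-y_i|.\]
If $y$ has $n-1$ points, the configuration obtained by adding a point $x$ has the density
\begin{equation}\label{ins}
p_n(y,x)=Q_n^{-1}w(y)e^{-bnU_y(x)}.
\end{equation}
Given disjoint compact intervals $A_\alpha$, let $S_{\bar k}$ be the set of configurations with $k_\alpha$ points
in $A_\alpha$ and no other points. Let $\PP_{\bar k}$ be the normalized measure $w(y)dy$ on $S_{\bar k}$. We write
$|\bar k|=\sum k_\alpha$ and denote the coordinate vectors by $e_\alpha$. The next lemma is a version of the usual
bound for outliers (cf.\ \cite{Jo,BG}).

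\begin{lemma}\label{l:1}
Let $\mu$ be stationary and supported in $\bigcup A_\alpha$. Assume that $U_\mu$ equals
$U_\alpha^*:=\min_{A_\alpha}U_\mu$ on $A_\alpha\cap\supp\mu$. Let $|\bar k|=n+O(1)$ and
$k_\alpha/n\to\mu(A_\alpha)$. Then

\noindent(i) $\PP_{\bar k}\{\W(\mu_y,\mu)>\delta\}\le e^{-c(\delta)n^2}$ for any $\delta>0$ and large $n$;

\noindent(ii) under $\PP_{\bar k}$ the mean density of points at $x\in A_\alpha$ is at most
$e^{-bn(U_\mu(x)-U_\alpha^*)+o(n)}$, uniformly in $x$.
\end{lemma}

\textit{Proof.} The energy $\int Vd\nu-L[\nu,\nu]$ is strictly convex, so $\mu$ is its only minimizer among the
measures on $\bigcup A_\alpha$ with the masses $\mu(A_\alpha)$. Hence (i) follows from the large deviation upper
bound of \cite{BAG}. The matching lower bound for the normalization is the Jensen inequality for independent
points distributed in $A_\alpha$ proportionally to $\mu$, or uniformly if $\mu(A_\alpha)=0$.

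With $\bar l=\bar k-e_\alpha$, the density in (ii) equals
\[k_\alpha\,\E_{\bar l}\,e^{-bnU_y(x)}\Big/\E_{\bar l}\int_{A_\alpha}e^{-bnU_y(t)}dt.\]
Fix $\eta>0$ and an interval $J\subset A_\alpha$ on which $U_\mu\le U^*_\alpha+\eta$. If $\mu_y$ is close to $\mu$,
then truncation of the logarithm gives $U_y\ge U_\mu-\eta$ on $A_\alpha$, and the Jensen inequality gives
\begin{equation}\label{Jen}
\int_{A_\alpha}e^{-bnU_y}dt\ge|J|\exp\Big\{-\frac{bn}{|J|}\int_JU_y\,dt\Big\}\ge|J|e^{-bn(U_\alpha^*+2\eta)}.
\end{equation}
By (i), the other $y$ contribute at most $e^{Cn-cn^2}$ to the numerator. $\square$

\medskip
\textit{Upper bound for $\gamma_n$.} If $D_V=0$, then $q=1$, and $\gamma_n\le C$ by (\ref{clt}) below. Otherwise
take a stationary $\mu$ and $0<D<D(\mu)$. We choose intervals as in Lemma \ref{l:1} such that
$U_\mu\ge U_\alpha^*+D$ at the endpoints of $A_\alpha$, and a vector $\bar k$ with $|\bar k|=n$ and
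$\PP(S_{\bar k})\le1/2$.

Let $\mu\ne\mu_V$. For each $x\in\supp\mu$ take the component of $\{U_\mu\le U_\mu(x)+D\}$ containing $x$.
Since $D<D(\mu)$, the minimum of $U_\mu$ on it is $U_\mu(x)$. For the same reason two such components which meet
have the same minimum, and so coincide. These are the $A_\alpha$. We have $\PP(S_{\bar k})\to0$, because
$\mu_n\to\mu_V$ under $\PP$, while $\mu_n\to\mu$ under $\PP_{\bar k}$.

Let $\mu=\mu_V$. Choose $x\in\mathbb R$ and $y\in\sigma$ with $B_{\mu_V}(x,y)>D$, and let $t$ be a maximum point
of $U$ between them. Take $A_1=[-M,t-\eta]$ and $A_2=[t+\eta,M]$ with $M$ large and $\eta$ small. Of any two
different vectors $\bar k$ allowed in Lemma \ref{l:1}, one has $\PP(S_{\bar k})\le1/2$.

Let $\varphi$ be Lipschitz, $0\le\varphi\le1$, with $\varphi=0$ outside $\bigcup A_\alpha$ and $\varphi=1$ at
those points of $A_\alpha$ where $U_\mu\le U^*_\alpha+D-\eta$. Put $f=\mathbf 1_{S_{\bar k}}\prod\varphi(\lambda_i)$.
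By Lemma \ref{l:1}(ii),
\[\E f^2=(1+o(1))\PP(S_{\bar k}),\qquad\D(f)\le\PP(S_{\bar k})\,e^{-bn(D-\eta)+o(n)}.\]
Also $(\E f)^2\le\PP(S_{\bar k})\E f^2\le\E f^2/2$. Hence $\limsup n^{-1}\log\gamma_n\le-bD_V$.

\medskip
\textit{Lower bound for $\gamma_n$.} From now on $A_\alpha=\sigma_{\alpha,\varepsilon}$ is the closed
$\varepsilon$-neighborhood of $\sigma_\alpha$, and $\sigma_\varepsilon=\bigcup\sigma_{\alpha,\varepsilon}$. Set
\[\theta_\alpha^*=\mu_V(\sigma_\alpha),\qquad Q_n(\bar k;h)=\int_{S_{\bar k}}w(y)e^{\sum h(y_i)}dy,\qquad
Q_n(\bar k)=Q_n(\bar k;0).\]
Let $\mathcal E(\theta,\widetilde V)$ be the minimum of $\int\widetilde Vd\nu-L[\nu,\nu]$ over positive measures on
$\sigma_\varepsilon$ with $\nu(\sigma_{\alpha,\varepsilon})=\theta_\alpha$. Let
$\mathcal S(\theta,\widetilde V)=\int\widetilde\rho\log\widetilde\rho$, where $\widetilde\rho$ is the density of the
minimizer. For $\widetilde V=V$ we denote this density by $\rho_\theta$, its effective potential by $U_\theta$, and
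the value of $U_\theta$ on the $\alpha$-th interval of its support by $U_\alpha^*(\theta)$.

We quote the refined form of the factorization of \cite{S1}. Part (i) is the fixed filling expansion of
\cite[Theorems 1.3, 1.4]{BG} (see also \cite{S2}). It is applied to $|\bar k|$ particles and to the potential
$n\widetilde V/|\bar k|$, which differs from $V$ by $O(n^{-1})$. Part (ii) is the smooth dependence of a regular
minimizer on the parameters \cite{KM,BG}; its formulas come from differentiating the Euler--Lagrange equations.

\begin{proposition}\label{p:1}
Let C1--C2 hold and let $\varepsilon$ be small.

\noindent(i) Let $|\bar k|\in\{n-1,n\}$ and $\theta=\bar k/n\to\theta^*$. Let $h$ be real on $\sigma_\varepsilon$,
and analytic and uniformly bounded in a fixed complex neighborhood of it. Then, with $\widetilde V=V-h/(bn)$,
\[\log Q_n(\bar k;h)=-bn^2\mathcal E(\theta,\widetilde V)+(b-1)\big(|\bar k|\log n+n\mathcal S(\theta,\widetilde V)\big)
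+c_\beta|\bar k|+c_1\log n+c_2+o(1).\]
Here $c_\beta=b\log2\pi+(b-1)(\log b-1)-\log\Gamma(b)$, and the real numbers $c_1,c_2$ depend only on $V$ and $\beta$.

\noindent(ii) The functions $\mathcal E$ and $\mathcal S$ are smooth near $(\theta^*,V)$. Along the line
$(\theta+t\dot\theta,V+t\dot V)$ the derivative of the minimizer at $t=0$ is the signed measure $\dot\mu$ on
$\supp\rho_\theta$ with masses $\dot\theta_\alpha$ for which $2L\dot\mu-\dot V$ is constant on each interval. The
increments of $\mathcal E$ and $\mathcal S$ are, respectively,
\begin{gather*}
t\Big(\sum_\alpha U_\alpha^*(\theta)\dot\theta_\alpha+\int\dot V\rho_\theta\Big)
+t^2\Big(\int\dot Vd\dot\mu-L[\dot\mu,\dot\mu]\Big)+O(t^3),\\
t\int(1+\log\rho_\theta)\,d\dot\mu+O(t^2).
\end{gather*}
\end{proposition}

Below $f=f_n$ is a sequence of bounded Lipschitz functions with $\E f^2=1$, where $n$ may run through a
subsequence. We write $\PP^f=f^2\PP$ and denote the corresponding expectation by $\E^f$. The next three lemmas
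show where $\PP^f$ can live when $\D(f)$ is small. In a fixed dimension this point of view is taken in \cite{DM}.

\begin{lemma}\label{l:2}
If $\D(f)=o(n^2)$, then the laws of $\mu_n$ under $\PP^f$ are tight, and each limit law is carried by the
stationary measures.
\end{lemma}

\begin{lemma}\label{l:3}
Let $\mu$ be stationary, and let $I$ be a closed interval, possibly unbounded, on which $U_\mu'\ne0$. Then $\mu$ has
a neighborhood $\mathcal U$ such that, for large $n$ and all $k$,
\[\PP^f\{\mu_n\in\mathcal U,\ \lambda_k\in I\}\le C\big(n^{-2}+n^{-1}\D(f)\big).\]
\end{lemma}

\begin{lemma}\label{l:4}
Let $\mu$ be stationary, $D>0$, and $x_0<x_1<x_2$. Assume that $U_\mu'>0$ on $[x_0,x_1]$, and that
$U_\mu(x)>U_\mu(x_0)$ and $B_\mu(x,x_0)<D$ for $x\in[x_1,x_2]$. If $\D(f)\le e^{-bnD+o(n)}$, then $\mu$ has a
neighborhood $\mathcal U$ such that
\[\PP^f\{\mu_n\in\mathcal U,\ \lambda_i\in[x_0,x_2]\text{ for some }i\}\to0.\]
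The same is true with left and right exchanged.
\end{lemma}

The fourth lemma gives fast relaxation at fixed $\bar k$. That the repulsion outweighs $V''$ on all but finitely
many modes was observed in \cite{BEY}.

\begin{lemma}\label{l:5}
Under C1--C2 the infimum $\gamma_*$ in (\ref{Hess}) is attained and positive, and
\begin{equation}\label{gs}
\iint_{\mathbb R^2}\Big(\frac{u(x)-u(y)}{x-y}\Big)^2dx\,dy\le\mathcal H(v),\qquad u=v\rho.
\end{equation}
For any $\gamma<\gamma_*$ there are $\varepsilon,\delta>0$ such that, for large $n$, the Hessian of
$-(bn)^{-1}\log p_n$ is at least $\gamma$ at all $\lambda\in\sigma_\varepsilon^n$ with $\W(\mu_n,\mu_V)\le\delta$.
\end{lemma}

Fix such $\gamma>0$, $\varepsilon$ and $\delta$, with $\varepsilon$ small. For $|\bar k|=n$ the set
$\mathcal C_{\bar k}=S_{\bar k}\cap\{\W(\mu_n,\mu_V)\le\delta\}$ is convex. Let $\pi_{\bar k}=\PP(\mathcal C_{\bar k})$,
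and let $f_{\bar k}$ be the mean of $f$ on $\mathcal C_{\bar k}$. The Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{loc}
\int_{\mathcal C_{\bar k}}(f-f_{\bar k})^2p_n\le\frac1{\gamma bn}\int_{\mathcal C_{\bar k}}|\nabla f|^2p_n.
\end{equation}
By Lemma \ref{l:1}(i), $\pi_{\bar k}=(1+o(1))Q_n(\bar k)/Q_n$ whenever $\bar k/n\to\theta^*$.

\begin{lemma}\label{l:6}
Let $D$ be such that $D(\mu)<D$ for all stationary $\mu\ne\mu_V$, and $B_{\mu_V}(x,y)<D$ for all $x\notin\sigma$,
$y\in\sigma$. If $\D(f)\le e^{-bnD+o(n)}$, then there are $\delta_n\to0$ with $n\delta_n\to\infty$ such that, for
$K_n=\{\bar k:|\bar k|=n,\ \|\bar k-n\theta^*\|\le n\delta_n\}$,
\begin{equation}\label{step}
\E\Big(f-\sum_{\bar k\in K_n}f_{\bar k}\mathbf 1_{\mathcal C_{\bar k}}\Big)^2\to0,\qquad
\sum_{\bar k\in K_n}\pi_{\bar k}\to1.
\end{equation}
\end{lemma}

\textit{Proof.} Let $\mu\ne\mu_V$ be stationary. Choose $x\in\supp\mu$ and $y$ with $U_\mu(y)<U_\mu(x)$ and
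$B_\mu(x,y)<D$, say $y<x$. Put $y_0=\sup\{t\le x:U_\mu(t)<U_\mu(x)\}$. Then $U_\mu\ge U_\mu(x)$ on $[y_0,x]$.
Since $R_\mu$ is a polynomial, $U_\mu'>0$ just to the left of $y_0$. Thus Lemma \ref{l:4} applies with
$x_0<x_1<y_0$ close to $y_0$ and $x_2>x$ close to $x$. But $\mu((x_0,x_2))>0$, so there is an eigenvalue in
$[x_0,x_2]$ whenever $\mu_n$ is close to $\mu$. Hence $\PP^f\{\mu_n\in\mathcal U\}\to0$ for some neighborhood
$\mathcal U$ of $\mu$. Countably many of these neighborhoods cover all stationary $\mu\ne\mu_V$. By
Lemma \ref{l:2}, $\mu_n\to\mu_V$ in $\PP^f$-probability.

Now apply Lemma \ref{l:4} to $\mu_V$, with $x_1=E_{2\alpha}+\varepsilon$, $x_2=E_{2\alpha+1}-\varepsilon$, and
$x_0>E_{2\alpha}$ close to $E_{2\alpha}$. For $\alpha=q$ take instead $x_2$ so large that $U'>0$ on $[x_2,\infty)$,
and use also Lemma \ref{l:3} for this half-line and $k=n$. The left half-line is treated in the same way. We get
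$\PP^f\{\lambda\in\sigma_\varepsilon^n\}\to1$. Therefore $\PP^f(\bigcup_{K_n}\mathcal C_{\bar k})\to1$ if
$\delta_n\to0$ slowly enough. Together with (\ref{loc}) this gives the first relation. The second one is the case
$f=1$. $\square$

\medskip
We now compare neighboring vectors $\bar k$. As in \cite{BEGK}, we keep only the derivative along a family of
parallel segments. Let $|\bar l|=n-1$ and $\|\bar l-n\theta^*\|\le2n\delta_n$. Denote by $\Omega_{\bar l}$ the set of
$y\in S_{\bar l}$ with all points in $\sigma_{\varepsilon/2}$ and with $\W(\mu_y,\mu_V)\le\delta_n'$. By
Lemma \ref{l:1}(i) we can let $\delta_n'\to0$ so slowly that the last restriction removes a fraction at most
$e^{-n^{3/2}}$ of the weight $w$, for all these $\bar l$. The expansion in Proposition \ref{p:1} does not depend on
$\varepsilon$. Hence it remains true with $S_{\bar l}$ replaced by $\Omega_{\bar l}$.

For $1\le\alpha<q$ put $J=[E_{2\alpha}+2\varepsilon/3,E_{2\alpha+1}-2\varepsilon/3]$ and
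\begin{equation}\label{kap}
\kappa(y)=\Big(bn\int_J\frac{dx}{p_n(y,x)}\Big)^{-1},\qquad\kappa_{\bar l,\alpha}=\int_{\Omega_{\bar l}}\kappa(y)\,dy.
\end{equation}
We claim that
\begin{equation}\label{chain}
\sum_{\bar l,\alpha}\kappa_{\bar l,\alpha}\big(f_{\bar l+e_\alpha}-f_{\bar l+e_{\alpha+1}}\big)^2\le(1+o(1))\D(f).
\end{equation}
Indeed, let $x_-\in J\cap\sigma_{\alpha,\varepsilon}$ and $x_+\in J\cap\sigma_{\alpha+1,\varepsilon}$. Then
$(y,x_-)\in\mathcal C_{\bar l+e_\alpha}$ and $(y,x_+)\in\mathcal C_{\bar l+e_{\alpha+1}}$. Write the difference in
(\ref{chain}) as
\[\big(f_{\bar l+e_\alpha}-f(y,x_-)\big)+\big(f(y,x_-)-f(y,x_+)\big)+\big(f(y,x_+)-f_{\bar l+e_{\alpha+1}}\big).\]
We take the $L_2$ norm with respect to $\kappa(y)dy$, uniform $x_\pm$, and the counting measure in $(\bar l,\alpha)$.
By the Schwarz inequality,
\[\kappa(y)\big(f(y,x_-)-f(y,x_+)\big)^2\le\frac1{bn}\int_J|\partial_xf|^2p_n(y,x)\,dx.\]
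The sets $\Omega_{\bar l}\times J$ are disjoint, so the squared norm of the middle term is at most $\D(f)$.
Next, $U_y\to U$ in $C^2(J)$, uniformly in $y\in\Omega_{\bar l}$. Since $\varepsilon$ is small, (\ref{ins}) gives
$\kappa(y)\le e^{-cn}p_n(y,x_\pm)$. By (\ref{loc}), the squared norms of the two other terms are
$O(e^{-cn})\D(f)$. This proves (\ref{chain}).

Suppose now that the lower bound of Theorem \ref{t:1} fails. Then for some $D>D_V$ there is a subsequence with
$\E f=0$, $\E f^2=1$ and $\D(f)\le e^{-bnD}$, and Lemma \ref{l:6} applies. We have $\max_JU\le U^*+D_V$, and
Proposition \ref{p:1} gives $Q_n(\bar l+e_{\alpha'})/Q_n(\bar l)=e^{-bnU^*+o(n)}$ for every $\alpha'$. Hence
\[\kappa_{\bar l,\alpha}\ge e^{-bnD_V-o(n)}\max\{\pi_{\bar l+e_\alpha},\pi_{\bar l+e_{\alpha+1}}\}.\]
By (\ref{chain}), $\pi_{\bar k}(f_{\bar k}-f_{\bar k'})^2\le e^{-cn}$ for any two neighboring vectors in our range.

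Fix $\bar k^*=n\theta^*+O(1)$ in $K_n$. Join $\bar k\in K_n$ to $\bar k^*$ by a path of $O(n)$ neighboring vectors
which stays within $O(1)$ of the segment $[\bar k,n\theta^*]$. On the hyperplane $\sum\theta_\alpha=1$ the function
$\mathcal E(\cdot,V)$ is convex and smooth, with its minimum at $\theta^*$. So each $\bar k'$ on the path satisfies
\[\mathcal E(\bar k'/n,V)\le\mathcal E(\bar k/n,V)+o(n^{-1}),\qquad
\mathcal S(\bar k'/n,V)=\mathcal S(\bar k/n,V)+o(1).\]
Proposition \ref{p:1} yields $\pi_{\bar k'}\ge e^{-o(n)}\pi_{\bar k}$. Summing along the path and then over $\bar k$,
we get $\sum_{K_n}\pi_{\bar k}(f_{\bar k}-f_{\bar k^*})^2\to0$. By (\ref{step}), this implies $f_{\bar k^*}^2\to1$ and
$\E f=f_{\bar k^*}+o(1)$, which contradicts $\E f=0$. $\square$

\section{Sharp asymptotics for one and two intervals}\label{s:3}

\textit{Proof of Theorem \ref{t:2}.} By the Rolle theorem $q=1$, so there is only one set
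$\mathcal C=\mathcal C_{\bar k}$. Let $\E f=0$, $\E f^2=1$ and $\D(f)=O(1)$. Lemma \ref{l:2} and Lemma \ref{l:3}, applied
to $\lambda_1$, $\lambda_n$ and the two half-lines outside $\sigma_\varepsilon$, give $\PP^f(\mathcal C)\to1$. In the
same way $\PP(\mathcal C)\to1$. Hence the left side of (\ref{loc}) tends to $1$. As $\gamma<\gamma_*$ is arbitrary,
$\liminf\gamma_n\ge\gamma_*$.

The opposite bound uses only C1--C2 and $q=1$. Let $\varphi\in C_c^\infty$ be a nonconstant polynomial near $\sigma$.
Write $\varphi=\sum\varphi_kT_k$ there, with the Chebyshev polynomials $T_k$ of the interval $\sigma$. The variable
$\sum\varphi(\lambda_i)-n\int\varphi\rho$ converges in law to a Gaussian with variance $\sum k\varphi_k^2/(4b)$
\cite{Jo,S2}. Therefore
\begin{equation}\label{clt}
\limsup\gamma_n\le4\int(\varphi')^2\rho\Big/\sum k\varphi_k^2.
\end{equation}
Let $\nu$ have the density $\sum k\varphi_kT_k$ with respect to the arcsine law of $\sigma$. Then
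$-L\nu=\varphi-\varphi_0$ on $\sigma$. The Fourier transform of $-L\nu$ is $\pi\widehat\nu/|\xi|$, and
$\int|\widehat\nu|^2|\xi|^{-1}d\xi=-2L[\nu,\nu]=\sum k\varphi_k^2$. Let $v$ be a minimizer in (\ref{Hess}) and
$u=v\rho$. The left side of (\ref{gs}) equals $\int|\xi||\widehat u|^2d\xi$, so the Parseval identity gives
\[\Big(\int\varphi'v\rho\Big)^2\le\frac14\Big(\int|\widehat\nu||\widehat u|\,d\xi\Big)^2\le\frac{\gamma_*}4\sum k\varphi_k^2.\]
Letting $\varphi'\to v$ in $L_2(\mu_V)$ in (\ref{clt}), we obtain $\limsup\gamma_n\le\gamma_*$. $\square$

\medskip
\textit{Proof of Theorem \ref{t:3}.} We write $\pi_j,f_j$ for $\bar k=(j,n-j)$, and $\kappa_j=\kappa_{\bar l,1}$ for
$\bar l=(j,n-1-j)$. Thus $\kappa_j$ links $j$ with $j+1$. We always assume that $j-n\theta_1^*=o(n)$.

We first compute $\kappa_j$. Put $\theta=\bar l/n$, and let $\zeta_\theta$ be the maximum point of $U_\theta$ on $J$.
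For $x$ near $\zeta$ set
\[N_j(x)=\int_{S_{\bar l}}p_n(y,x)\,dy=e^{-bnV(x)}Q_n(\bar l;h_x)/Q_n,\qquad h_x=2b\log|x-\cdot|.\]
Since $U_y\to U$ in $C^2(J)$, the Laplace method in the single variable $x$ gives, uniformly in $y\in\Omega_{\bar l}$,
\[\kappa(y)=(1+o(1))\Big(\frac{|U''(\zeta)|}{2\pi bn}\Big)^{1/2}p_n(y,\zeta_\theta)\,e^{-bn(\max_JU_y-U_y(\zeta_\theta))}.\]
Here $0\le\max_JU_y-U_y(\zeta_\theta)\le CU_y'(\zeta_\theta)^2$. As $U_\theta'(\zeta_\theta)=0$, the variable
$nU_y'(\zeta_\theta)$ is a linear statistic centered by $n\rho_\theta$. Proposition \ref{p:1} with
$h=h_{\zeta_\theta}\pm(\zeta_\theta-\cdot)^{-1}$ shows that it has bounded exponential moments under the normalized
measure $p_n(y,\zeta_\theta)dy$. Hence
\begin{equation}\label{kN}
\kappa_j=(1+o(1))\Big(\frac{|U''(\zeta)|}{2\pi bn}\Big)^{1/2}N_j(\zeta_\theta).
\end{equation}

Let $j-n\theta_1^*$ be bounded. We use Proposition \ref{p:1}(ii) at $\theta^*$ with $t=1/n$. For $\pi_j$ we have
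$\dot V=0$ and $\dot\mu=(j-n\theta_1^*)\psi$. For $N_j(x)$ we have
\[\dot V=-2\log|x-\cdot|,\qquad\dot\mu=\xi\psi-\omega_x,\qquad\xi=j+a_x-n\theta_1^*,\]
because $L\omega_x(z)=\log|z-x|+G(z,x)-G(\infty,x)$. The same identity gives
$\int\dot Vd\dot\mu-L[\dot\mu,\dot\mu]=\tau\xi^2+\log r_x$. Up to a term common to all $\log\pi_j$ and $\log N_j(x)$,
we thus find
\begin{multline*}
\log N_j(x)=-bn(U(x)-U^*)-b\tau\xi^2+(b-1)\xi\int\log\rho\,d\psi\\
-b\log r_x-(b-1)(1+\log n+\log\hat\rho_x)-c_\beta+o(1).
\end{multline*}
For $\log\pi_j$ only the two terms with $\xi$ remain, with $\xi=j-n\theta_1^*$. Completing the square, we obtain
numbers $Z_n$ such that
\begin{align}\label{piN}
\pi_j&=Z_n\,e^{-b\tau(j-s_n)^2+o(1)},\\
N_j(x)&=Z_n\frac{\Gamma(b)}{2\pi r_x}(2\pi bn\,r_x\hat\rho_x)^{1-b}e^{-bn(U(x)-U^*)}e^{-b\tau(j+a_x-s_n)^2+o(1)},\notag
\end{align}
uniformly in $x$ near $\zeta$. Since $\zeta_\theta=\zeta+O(n^{-1})$, formula (\ref{kN}) becomes
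\begin{equation}\label{kj}
\kappa_j=Z_nt_n\,e^{-b\tau(j+a_\zeta-s_n)^2+o(1)}.
\end{equation}

For general $j$ we expand at $\theta=\bar l/n$ instead. This gives, for $\alpha=1,2$,
\[\log(\kappa_j/\pi_{\bar l+e_\alpha})=(1/2-b)\log n-bn\big(U_\theta(\zeta_\theta)-U_\alpha^*(\theta)\big)+O(1).\]
The derivative of $U_\theta$ at $\theta^*$ in the direction $(1,-1)$ is $-2L\psi$. The function $L\psi$ is bounded and
harmonic outside $\sigma$, and its value on $\sigma_2$ exceeds that on $\sigma_1$ by $\tau$. So the derivative of
the last bracket is $-2\tau(1-a_\zeta)$ for $\alpha=1$, and $2\tau a_\zeta$ for $\alpha=2$. We obtain
\begin{align}\label{far}
\log\frac{\kappa_j}{t_n\pi_{j+1}}&=\big(2b\tau(1-a_\zeta)+o(1)\big)(j-s_n)+O(1),\\
\log\frac{\kappa_j}{t_n\pi_j}&=-\big(2b\tau a_\zeta+o(1)\big)(j-s_n)+O(1).\notag
\end{align}

Pass to a subsequence along which $s_n-[s_n]\to s$. Let $\E f=0$, $\E f^2=1$ and $\D(f)\le Ct_n$. By C3,
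Lemma \ref{l:6} applies with $D=\Delta$. Since $0<a_\zeta<1$, it follows from (\ref{far}) that for any $M$ there is
$j_0$ such that $\pi_{j+1}\le M^{-1}\min\{\pi_j,\kappa_j/t_n\}$ for $j\ge s_n+j_0$. Then
\begin{equation}\label{tail}
\pi_{j+1}f_{j+1}^2\le\frac2M\pi_jf_j^2+\frac2{Mt_n}\kappa_j(f_{j+1}-f_j)^2.
\end{equation}
By (\ref{chain}), the sum of the right sides is $O(M^{-1})$. The left tail is bounded in the same way, and so are
the tails of $\pi_j$. In particular $Z_n^{-1}\to\sum_je^{-b\tau(j-s)^2}$. Along a further subsequence,
$Z_n^{1/2}f_{j+[s_n]}$ tends to a limit $\Phi_j$ for each $j$. By (\ref{step}), (\ref{piN}) and the tail bounds,
$\Phi$ satisfies both constraints in (\ref{Lam}). Now (\ref{chain}), (\ref{kj}) and the Fatou lemma give
$\liminf\D(f)/t_n\ge\Lambda(s)$. Hence $\liminf\gamma_n/t_n\ge\Lambda(s)$.

Sequences which are constant near $+\infty$ and near $-\infty$ suffice in (\ref{Lam}). Indeed, freezing $\Phi$
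beyond $\pm j_0$ does not increase the first sum, and it changes $\Phi$ by $o(1)$ in the weighted $\ell_2$ norm as
$j_0\to\infty$. So $\Lambda$ is upper semicontinuous. The argument based on (\ref{tail}), applied to the weights of
(\ref{Lam}), shows that $\Lambda$ is lower semicontinuous and that the infimum is attained. Thus $\Lambda$ is
continuous and positive. Its periodicity is clear.

It remains to prove that $\limsup\gamma_n/t_n\le\Lambda(s)$. Take an admissible sequence $\Phi$ of the above kind
and extend it to $\mathbb R$ by linear interpolation. Fix a small $\eta$. Let $\chi=1$ to the left of $\zeta-\eta$,
$\chi=0$ to the right of $\zeta+\eta$, and
\[\chi'(x)=-e^{bnU(x)}\Big/\int_{\zeta-\eta}^{\zeta+\eta}e^{bnU(t)}dt,\qquad|x-\zeta|<\eta.\]
Let $\varphi$ be a Lipschitz cutoff which is supported in some $[-M,M]$ and equals $1$ where $U\le U^*+\Delta+1$. Put
\[f=Z_n^{-1/2}\,\Phi\Big(\sum\chi(\lambda_i)-[s_n]\Big)\prod\varphi(\lambda_i).\]
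This function is uniformly bounded, and by (\ref{piN}) its variance tends to $1$. By Lemma \ref{l:1}(ii) for the
single interval $[-M,M]$, the derivatives of $\varphi$ contribute $o(t_n)$ to $\D(f)$. The remaining part is at most
\[\frac1{bnZ_n}\int\chi'(x)^2dx\int\Phi'\Big(\chi(x)+\sum\chi(y_i)-[s_n]\Big)^2p_n(y,x)\,dy,\]
where $y$ runs over the configurations of $n-1$ points in $[-M,M]$.

By Lemma \ref{l:1}(ii), the $y$ with a point outside $\sigma_\varepsilon$ carry a fraction at most $e^{-cn}$ of the
weight $w$. By (\ref{Jen}), $\int w\le Q_ne^{bnU^*+o(n)}$. Also $U_y\ge U-o(1)$ outside a set of relative weight
$e^{-n^{3/2}}$, and $U_y\ge-C$ always. Hence these $y$ contribute at most $e^{-bn\Delta-cn+o(n)}=o(t_n)$. The other
$y$ contribute the finite sum
\[\frac1{bnZ_n}\sum_j(\Phi_{j+1}-\Phi_j)^2\int\chi'(x)^2N_{j+[s_n]}(x)\,dx.\]
By (\ref{piN}) and the Laplace method, it equals
$(1+o(1))\,t_n\sum_je^{-b\tau(j+a_\zeta-s)^2}(\Phi_{j+1}-\Phi_j)^2$. Minimizing over $\Phi$, we obtain (\ref{EK}). $\square$

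\medskip
\textit{Proof of Theorem \ref{t:4}.} By (\ref{R}), $R_\mu-P$ is affine for any stationary $\mu$. The function
$V'-2g_\mu$ is analytic outside the support, and $R_\mu\le0$ on it. Hence $R_\mu=M^2X$, where $X$ is the monic
polynomial with simple zeros at the endpoints of the support and $M$ is a real monic polynomial.

(i) If all zeros of $M$ were real, the same would hold for $R_\mu$ and for $P''=R_\mu''$. So $M$ is a positive
quadratic polynomial, and the support is one interval. Then $U_\mu'$ is negative to the left of it and positive to
the right. Therefore $\mu=\mu_V$, and all assumptions of Theorem \ref{t:2} hold. For $h=0$ we have
$P''=30x^4-24cx^2+2(c^2-4)$, which has a non-real zero if $c<2$. (For $0<c<2$ the uniqueness goes back to \cite{DGM}.)

(ii) For $\mu_V$ the polynomial $M$ is linear, and by the Rolle theorem its zero $\zeta$ lies between the intervals.
This gives C2 and all of C3 except the bound on $D(\mu)$.

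Let $\mu\ne\mu_V$ be stationary with $D(\mu)>0$. Take $x\in\supp\mu$ and $y$ with $U_\mu(y)<U_\mu(x)$, say $y<x$. Let
$t$ be a maximum point of $U_\mu$ on $[y,x]$. Since $D(\mu)>0$, it lies outside the support, and so $M(t)=0$. The
minimum of $U_\mu$ on $(-\infty,t]$ is attained on an interval of the support or at another zero of $M$. Counting
multiplicities, $R_\mu$ therefore has a double zero at $t$ and two zeros on each side of $t$. These are all its zeros.
By the Rolle theorem, $P''$ has two zeros on each side of $t$. So $t$ lies in the interval $T$ between the middle
zeros of $P''$, on which $P''>0$, and
\[R_\mu(z)=R_t(z):=P(z)-P(t)-P'(t)(z-t).\]
The same description holds for $\mu_V$, with $t=\zeta$.

Let $\Delta_+(t)$ and $\Delta_-(t)$ be the integrals of $R_t^{1/2}$ over the intervals between $t$ and the nearest
zeros of $R_t$ on the right and on the left. We have $\partial_tR_t(z)=-P''(t)(z-t)$, and $R_t>0$ on
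$T\setminus\{t\}$. Hence $\Delta_+$ strictly decreases and $\Delta_-$ strictly increases with $t$. Moreover,
$\Delta_\pm(\zeta)=\Delta$. For our $\mu$ we have $\Delta_+(t)=B_\mu(x,y)<\Delta_-(t)$. Thus $t>\zeta$, and
$D(\mu)\le\Delta_+(t)<\Delta$.

(iii) Here $R_{\mu_V}=x^2((x^2-c)^2-4)$. So $\zeta=0$, $|U''(0)|=\sqrt{c^2-4}$, and
$\Delta=\frac12\int_2^c\sqrt{t^2-4}\,dt$. By symmetry $a_0=1/2$ and $s_n=n/2$. The map $x\mapsto x^2$ sends $\sigma$ to
$[c-2,c+2]$, and the Joukowski map of this interval gives $r_0=\sqrt{c^2-4}$ and
$2\pi\hat\rho_0=(c^2-4)w^{-3/2}$. The density of $\psi$ is proportional to $\pm|X|^{-1/2}$, so
\[\tau=\pi\int_{E_2}^{E_3}|X|^{-1/2}dx\Big/\int_{E_1}^{E_2}|X|^{-1/2}dx=\frac{2\pi K(k)}{K(\sqrt{1-k^2})}.\]
It remains to substitute these values in (\ref{EK}). $\square$

\section{Bounds for the measures $\PP^f$ and for the Hessian}\label{s:4}

For any $\beta>0$ the density $p_n$ vanishes on the boundary of its domain, and $\nabla p_n=bnFp_n$ is integrable.
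So we can integrate by parts against any Lipschitz vector field $Y$. With the Schwarz inequality this gives
\begin{equation}\label{ibp}
\Big|\E^f\Big\{\frac1{bn}\mathrm{div}\,Y+F\cdot Y\Big\}\Big|=\frac2{bn}\big|\E\{f\,Y\cdot\nabla f\}\big|
\le2\Big(\frac{\D(f)}{bn}\,\E^f|Y|^2\Big)^{1/2}.
\end{equation}

\textit{Proof of Lemma \ref{l:2}.} For $Y=\lambda$, inequality (\ref{ibp}) yields
\[\E^f\!\int xV'd\mu_n\le C+Cn^{-1}\D(f)^{1/2}\Big(\E^f\!\int x^2d\mu_n\Big)^{1/2}.\]
Hence $\E^f\int x^{2m}d\mu_n\le C$, which gives tightness. For $v\in C_c^\infty$ the functional $A_v$ of (\ref{stat}) is
bounded and continuous, and $|\partial_iA_v(\mu_n)|\le C/n$. Take $Y_i=n^{-1}A_v(\mu_n)v(\lambda_i)$. Then
$F\cdot Y=A_v(\mu_n)^2+O(n^{-1})$, $\mathrm{div}\,Y=O(1)$ and $|Y|^2=O(n^{-1})$. So
\[\E^fA_v(\mu_n)^2\le Cn^{-1}\big(1+\D(f)^{1/2}\big)\to0.\]
It remains to let $v$ run through a countable dense set. $\square$

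\medskip
\textit{Proof of Lemma \ref{l:3}.} By symmetry we may assume that $U_\mu'>0$ on $I$. Choose $\eta>0$ such that
$U_\mu'>0$ on the closed $4\eta$-neighborhood of $I$. The closed $2\eta$-neighborhood $I'$ of $I$ is then at distance at
least $2\eta$ from $\supp\mu$.

The force $F_k$ is unbounded, so we replace $\lambda_k$ by a smoothed version. Define $z=z(\lambda)>\lambda_k$ by
\[\Sigma_2=n\eta^{-2},\qquad\text{where}\quad\Sigma_r=\sum_{i\le k}d_i^{-r},\quad d_i=z-\lambda_i.\]
This definition is suggested by the formula for the edge of a free convolution \cite{Bi} and by the barrier
functions of \cite{BSS}. We have $\eta n^{-1/2}\le d_k\le\eta$. For $i\le k$,
\[w_i:=\partial_iz=d_i^{-3}/\Sigma_3,\qquad\partial_i^2z=3\big(d_i^{-4}(1-2w_i)+w_i^2\Sigma_4\big)/\Sigma_3.\]
Thus $\sum w_i=1$ and $\sum\partial_i^2z\le6\Sigma_4/\Sigma_3\le6/d_k\le Cn^{1/2}$. Using the identity
\[\frac{d_i^{-3}-d_j^{-3}}{\lambda_i-\lambda_j}=d_i^{-3}d_j^{-1}+d_i^{-2}d_j^{-2}+d_i^{-1}d_j^{-3},\]
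we obtain
\begin{equation}\label{Lz}
\mathcal Lz\le\frac{2\Sigma_1}n+\frac{\Sigma_2^2}{n\Sigma_3}-\frac2n\sum_{i\le k<j}\frac{w_i}{\lambda_j-\lambda_i}
-\sum_{i\le k}w_iV'(\lambda_i)+Cn^{-1/2}.
\end{equation}
We claim that there are $c,\delta>0$ such that, for large $n$ and all $k$,
\begin{equation}\label{drift}
\mathcal Lz\le-c\qquad\text{if}\quad z\in I',\quad\W(\mu_n,\mu)\le2\delta.
\end{equation}
It suffices to consider sequences of configurations with $n\to\infty$, $\mu_n\to\mu$ and
$z\to z_0\in I'\cup\{+\infty\}$.

Let $z_0$ be finite. The interval $J=[z_0-3\eta/2,z_0+3\eta/2]$ contains $\lambda_k$ and only $o(n)$ eigenvalues. The
eigenvalues to the left of $J$ contribute at most $(1/4+o(1))n\eta^{-2}$ to $\Sigma_2$. So those in $J$ contribute at
least $n\eta^{-2}/2$, and the H\"older inequality gives $\Sigma_3/n\to\infty$. By the Schwarz inequality they contribute
$o(n)$ to $\Sigma_1$. Hence the sum of the first two terms in (\ref{Lz}) tends to $2\int_{x<z_0}(z_0-x)^{-1}d\mu$. Next,
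\[\sum w_i\big(d_i+d_i^{2m-1}\big)=\Big(\Sigma_2+\sum d_i^{2m-4}\Big)\Big/\Sigma_3=O(n/\Sigma_3)\to0.\]
Therefore $\sum w_i\lambda_i\to z_0$ and $\sum w_iV'(\lambda_i)\to V'(z_0)$. In the third term we keep only the
$\lambda_j$ to the right of $J$ and apply the Jensen inequality to the weights $w_i$. Its upper limit is then at most
$2\int_{x>z_0}(z_0-x)^{-1}d\mu$. Altogether $\limsup\mathcal Lz\le-U_\mu'(z_0)<0$.

Let $z_0=+\infty$. We always have $\Sigma_2^2/\Sigma_3\le\Sigma_1\le n/\eta$. So the first two terms are bounded,
$\Sigma_3\ge n\eta^{-3}$, and $\sum w_id_i\le\eta$. At least half of the weight thus lies within $2\eta$ of $z$. The
negative terms of $\sum w_iV'(\lambda_i)$ have total size at most $C\sum(1+|\lambda_i|)^{2m-4}/\Sigma_3=O(1)$.
Hence $\mathcal Lz\to-\infty$, and (\ref{drift}) is proved.

Let $\phi$, $0\le\phi\le1$, be a product of Lipschitz cutoffs in $z$ and in $\W(\mu_n,\mu)$. We require that $\phi=0$
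outside the set in (\ref{drift}), and that $\phi=1$ if $\mathrm{dist}\{z,I\}\le\eta$ and $\W(\mu_n,\mu)\le\delta$. Then
$|\nabla\phi|\le C$ and $|\nabla z|\le1$. For $Y=\phi^2\nabla z$, inequalities (\ref{ibp}) and (\ref{drift}) give
\[c\,\E^f\phi^2\le C\big(n^{-1}+n^{-1/2}\D(f)^{1/2}\big)\big(\E^f\phi^2\big)^{1/2}.\]
Since $\phi=1$ when $\lambda_k\in I$ and $\W(\mu_n,\mu)\le\delta$, the lemma follows. $\square$

\medskip
\textit{Proof of Lemma \ref{l:4}.} Summing the bound of Lemma \ref{l:3} over $k$, we may discard the configurations
with an eigenvalue in $[x_0,x_1]$. It remains to estimate, for each $j$, the event
\[\{\mu_n\in\mathcal U,\ \lambda_{j-1}<x_0,\ \lambda_j\in[x_1,x_2]\},\]
with the convention $\lambda_0=-\infty$, $\lambda_{n+1}=+\infty$. Choose an interval
$I_0=[y_1,y_2]\subset(x_0,x_1)$ with $\max_{I_0}U_\mu<\min_{[x_1,x_2]}U_\mu$.

Take a configuration in the event and fix all its coordinates except $x=\lambda_j$. Write $p(x)$ and $f(x)$ for the
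resulting functions on $[y_1,x_3)$, where $x_3=\min\{x_2,\lambda_{j+1}\}$. We have $1/t\le t/(t^2+\eta^2)$ for $t<0$,
and $1/t\le t/(t^2+\eta^2)+C\eta^2$ for $t\ge y_1-x_0$. Therefore
\[\frac1{bn}(\log p)'(x)\le\frac2n\sum_{i\ne j}\Re\frac1{x+\mathrm i\eta-\lambda_i}-V'(x)+C\eta^2.\]
The function $g_\mu$ is continuous up to the real axis, and $2\Re g_\mu(x+\mathrm i0)-V'(x)=-U_\mu'(x)$. Given
$\epsilon>0$, we can choose first $\eta$ and then $\mathcal U$ so that the right side is at most $\epsilon-U_\mu'(x)$
for large $n$. Thus
\[p(x)\le p(t)\,e^{bn(U_\mu(t)-U_\mu(x)+C\epsilon)},\qquad y_1\le t\le x<x_3.\]
Let $\epsilon$ be small and $x\ge x_1$. Then the exponential is at most $e^{-cn}$ for $t\in I_0$, and at most
$e^{bnD-cn}$ for all $t\in[y_1,x]$.

Multiply the inequality $f(x)^2\le2f(t)^2+C\int_{y_1}^x(f')^2$, $t\in I_0$, by $p(x)$. Integrating in $x$ and averaging
in $t$, we get
\[\int_{x_1}^{x_3}f^2p\le Ce^{-cn}\int_{I_0}f^2p+Ce^{bnD-cn}\int_{y_1}^{x_3}(f')^2p.\]
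Now integrate over the other coordinates and sum over $j$. The total is at most
$Cne^{-cn}\big(1+e^{bnD}\D(f)\big)$, which tends to zero. $\square$

\medskip
\textit{Proof of Lemma \ref{l:5}.} Put $k_\eta(t)=(t^2+\eta^2)^{-1}$. Let $\mathcal H_\eta$ be the form (\ref{Hess}) with
$(x-y)^{-2}$ replaced by $k_\eta(x-y)$. For $u=v\rho$ we have
\[(u(x)-u(y))^2=\rho(x)\rho(y)(v(x)-v(y))^2+(\rho(x)-\rho(y))\big(v(x)^2\rho(x)-v(y)^2\rho(y)\big).\]
Integrate this identity against $k_\eta(x-y)$. The last term gives $2\int v^2\rho\,\Gamma_\eta$, where
\[\Gamma_\eta(x)=\int k_\eta(x-y)(\rho(x)-\rho(y))\,dy=\eta^{-1}\Im\big(g_{\mu_V}(x+\mathrm i\eta)-g_{\mu_V}(x+\mathrm i0)\big).\]
By (\ref{R}) and C2, inside $\sigma$ we have $\rho|\Gamma_\eta|\le C$ and $\Gamma_\eta\to\Re g_{\mu_V}'=V''/2$ as
$\eta\to0$. This proves (\ref{gs}), with equality, for bounded $v$. The general case follows by truncation of $v$ and
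the Fatou lemma. In particular $\mathcal H(v)>0$ for $v\ne0$.

The Hessian of $-(bn)^{-1}\log p_n$ is the quadratic form
\[\mathcal H_\lambda(v)=\frac1n\sum_{i\ne j}\Big(\frac{v_i-v_j}{\lambda_i-\lambda_j}\Big)^2+\sum_iV''(\lambda_i)v_i^2.\]
Consider any sequence of configurations with $\mu_n\to\mu_V$ and $\max_i\mathrm{dist}\{\lambda_i,\sigma\}\to0$, and
vectors $v^{(n)}$ with $|v^{(n)}|^2=n$. We must show that $\liminf n^{-1}\mathcal H_\lambda(v^{(n)})\ge\gamma_*$.

Regard $\lambda$ and $v^{(n)}$ as step functions on $(0,1)$. Identify $L_2(\mu_V)$ with $L_2(0,1)$ by the quantile
function $x(t)$ of $\mu_V$. Then $\lambda(t)\to x(t)$ in measure. Passing to a subsequence, we may assume that
$v^{(n)}\to v$ weakly. We have
\[n^{-1}\mathcal H_\lambda(v^{(n)})\ge\int m_n\,(v^{(n)})^2dt-2\iint k_\eta(\lambda(t)-\lambda(t'))\,v^{(n)}(t)v^{(n)}(t')\,dt\,dt',\]
where $m_n(t)=(V''+2k_\eta*\mu_n)(\lambda(t))$. For fixed $\eta$ the kernels converge in the Hilbert--Schmidt norm. The
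functions $m_n$ are uniformly bounded and converge in measure, and
\[m_n\ge M_\eta-o(1),\qquad M_\eta=\min_\sigma\,(V''+2k_\eta*\mu_V).\]
Writing $v^{(n)}=v+(v^{(n)}-v)$, we get
\[\liminf n^{-1}\mathcal H_\lambda(v^{(n)})\ge\mathcal H_\eta(v)+M_\eta(1-\|v\|^2).\]
By C2, $\int(x-y)^{-2}d\mu_V(y)=\infty$ at every $x\in\sigma$. So $M_\eta\to\infty$ as $\eta\to0$, by the Dini theorem.
Also $\mathcal H_\eta(v)$ increases to $\mathcal H(v)$. Hence, if the lower limit is finite, then $\|v\|=1$ and the lower
limit is at least $\mathcal H(v)\ge\gamma_*$.

The same argument applies with $\lambda(t)=x(t)$ to a minimizing sequence for (\ref{Hess}). It shows that $\gamma_*$ is
attained, and therefore $\gamma_*>0$. $\square$

\end{document}
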